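# p-adic periods and open sets of geometric representations

Claude

*Autonomous unpublished manuscript*

## Introduction.

The Hodge structures of smooth projective complex varieties move in countably many families, and each family obeys Griffiths transversality. So, in a period domain where transversality is a nontrivial condition, the points of geometric origin form a meagre set. Subquotients bring nothing new, because polarizable Hodge structures are semisimple.

Let $K$ be a finite extension of $\mathbb Q_p$. Call a p-adic representation of $G_K$ *geometric* if it is a subquotient of $H^i_{\text{ét}}(X_{\bar K},\mathbb Q_p)(j)$ for a smooth projective $K$-variety $X$. The period isomorphism
$$H^\cdot_{\rm dR}(X)\otimes_K {\rm B_{dR}}\simeq H^\cdot_{\text{ét}}(X_{\bar K},\mathbb Q_p)\otimes {\rm B_{dR}}$$
and its semi-stable refinement (see [B1], [B2] and the references there) describe such a representation, over a finite extension of $K$, by a filtered $(\varphi,N)$-module. The local counterpart of the Fontaine–Mazur problem [FM] asks which modules occur.

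Fix an isocrystal $D$ of rank $r$ and *weights* $h_1\le\dots\le h_r$, the jumps of the filtration. The admissible filtrations on $D_K$ form an open subset of a flag manifold, the period domain of [RZ]. The weights $0,1$ are the range of abelian varieties (see, e.g., [V]). For $h_r-h_1\ge2$ transversality restricts the motion of the filtration in any family, as it does over $\mathbb C$. The automorphisms of $D$ cannot make up for this when $K$ is large, since they form a group of dimension $\le r^2$. One is led to expect that the geometric points are again meagre. We show that this is false.

**Theorem.** *Let $h_1\le\dots\le h_r$ be integers, not all equal. Suppose that $h_1$ and $h_r$ occur once each, or that $p>r+1$. Then there are a finite extension $K_1/\mathbb Q_p$ and a rank $r$ isocrystal $D$ over its residue field with the following property. For every finite extension $K/K_1$ there is a nonempty open set of filtrations on $D_K$ with weights $h_i$, all of which define irreducible geometric crystalline representations. If $p>r+1$, one can take $D$ isoclinic.*

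In particular, all regular weights are covered, in every rank and for every $p$. The theorem is deduced from an openness theorem (see 3.1): for suitable local systems $\mathbb L$ on a curve $C$, *every* small deformation of the Hodge filtration on $B=H^1(C_{\bar K},j_*\mathbb L)$, horizontal or not, is geometric.

This falls short of a converse to the comparison theorem. We obtain neither whole period domains nor all isocrystals. The result does suggest that every de Rham representation of $G_K$ whose Frobenius is semisimple, with Weil numbers as eigenvalues, may be geometric. We do not prove this.

Here is the idea. Twist $\mathbb L$ by a double cover of $C$ branched at $m$ pairs of nearby points. If the stalks of $\mathbb L$ there are of Tate type, the $(\varphi,N)$-module of the twisted cohomology is $B\oplus U$, where $U$ is large but ordinary. The Hodge filtration mixes $B$ with $U$. However, $B$ survives as a subquotient, with a displaced filtration, provided that all "paths" from $B$ to $B$ through $U$ vanish. Paths in an ordinary module only go down, so the number of equations depends on $K$ but not on $m$. The key lemma says that, to first order, the values of these paths and the displacement can be prescribed independently. The contraction principle then finishes the proof. Two features that have no complex analogue are used: $[K:\mathbb Q_p]$ is finite, and local Galois representations need not be semisimple.

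Several tools are borrowed. Detecting subquotients by closed paths comes from the invariant theory of quivers [LP]. The Zariski density of a p-adic period map is derived from monodromy, as in [LV]. The Mayer–Vietoris argument of 3.3 follows [CI], and the computation of 5.1 is a variant of the classical pinching formula [Fa]. The proposition in 1.2 is a simple geometric relative of the local monodromy theorems of [Sh], [DMY], [Du].

## 1. Frobenius structures near the boundary.

**1.1.** *Conventions.* Let $K_0\subset K$ be the maximal unramified subfield, $q$ the order of the residue field, and $\varphi_K=\varphi^{[K_0:\mathbb Q_p]}$. We normalize $v(p)=1$, $\log p=0$. A semi-stable representation and its filtered $(\varphi,N)$-module are denoted by the same letter; $\mathbb Q_p(-1)$ has weight 1. Subrepresentations correspond to submodules with $t_H=t_N$, see [CF].

If the restriction of $V$ to $G_{K'}$ is geometric for a finite extension $K'/K$, then so is $V$. Indeed, $V$ embeds into the induced representation, and a $K'$-variety can be viewed as a $K$-variety.

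A *Frobenius structure* on a finite-dimensional $K$-space $H$ is a $G_K$-stable $\mathbb Q_p^{\rm nr}$-form of $H\otimes_K\mathbb C_p$, together with the usual operators $\varphi$, $N$ on it commuting with $G_K$. These objects form an abelian tensor category. If inertia acts trivially on the form, the structure amounts to a $(\varphi,N)$-module over $K_0$.

We use the following input from Hyodo–Kato theory ([CN] 1.3 and §4, [B2]). *The de Rham cohomology of a quasi-compact smooth dagger variety over $K$ carries a Frobenius structure compatible with pullbacks and with Mayer–Vietoris boundary maps. For a smooth projective variety it is the structure that the period isomorphism transports from $D_{\rm pst}$ of the étale cohomology.*

**1.2.** Let $\Delta$ be a polydisc with coordinates $t_1,\dots,t_l,\epsilon_1,\dots,\epsilon_m$, and let $\Delta^*$ be the locus where all $\epsilon_i\ne0$. Consider a smooth projective family over $\Delta^*$. Suppose that its de Rham cohomology is identified with
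$$\big(H\otimes\mathcal O,\ d+\textstyle\sum N_i\,d\epsilon_i/\epsilon_i\big),\tag{1.2.1}$$
where the $N_i$ are commuting nilpotent operators on $H$. For an algebraic family with unipotent local monodromy such an identification exists on a small polydisc, and $H$ is the fiber of Deligne's canonical extension at the center (see [Ke] §3.2).

**Proposition.** *There is a Frobenius structure $(H^\natural,\varphi,N_0)$ on $H$ for which the $N_i:H\to H(-1)$ are morphisms, and such that the Frobenius structure of the fiber at any $(t,\epsilon)\in\Delta^*(K)$ is the image of*
$$\big(H^\natural,\ \varphi,\ N_0+\textstyle\sum v(\epsilon_i)N_i\big)$$
*under $\exp(-\sum\log(\epsilon_i)N_i)$.*

*Proof.* For the Tate curve $E_i$ with parameter $\epsilon_i$ this is the known formula, with $N_0=0$ (see [CI]; it fixes our normalization of $N$). Hence the assertion holds for tensor products of the $H^1(E_i)$ and for their duals.

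We claim that for any family as above, $\bigcap\operatorname{Ker}N_i$ is a Frobenius substructure of each fiber, independent of the point. Given two points, choose a product $A\subset\Delta^*$ of closed dagger discs and annuli containing both, and let $Z$ be the total space over $A$. By Laurent expansion, the horizontal sections of (1.2.1) over $A$ are the constants killed by all $N_i$. The Leray spectral sequence degenerates by [De], so $H^\cdot_{\rm dR}(Z)$ maps onto this space of sections. Thus the restrictions of $H^\cdot_{\rm dR}(Z)$ to the two fibers are one and the same linear map, with image $\bigcap\operatorname{Ker}N_i$. Both are morphisms of Frobenius structures, and the claim follows.

Choose $k$ with $N_i^{k+1}=0$ for all $i$. Let $T$ be the dual of $\bigotimes_iH^1(E_i)^{\otimes k}$, with residues $M_i$. Apply the claim to the product of our family with $\prod E_i^k$. We see that the space $S$ of linear maps $s:T\to H$ with $sM_i=N_is$ has a Frobenius structure independent of the point, and that the evaluation $S\otimes T\to H$ is a morphism at every point. It is surjective, because $K[M_1,\dots,M_m]/(M_i^{k+1})$ is a direct summand of $T$.

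Transport the structure at $(t,\epsilon)$ by $\exp(\sum\log(\epsilon_i)M_i)$ on $T$ and by $\exp(\sum\log(\epsilon_i)N_i)$ on $H$. The evaluation remains a morphism. On its source the form and $\varphi$ are now constant, and the monodromy operator is $N_S+\sum v(\epsilon_i)M_i$. Passing to the quotient $H$, we get the proposition. ∎

## 2. Paths and subquotients.

**2.1.** In this section $K/\mathbb Q_p$ is Galois with group $\Sigma$. Let $B$ be an admissible filtered $(\varphi,N)$-module with weights in $[0,n]$. Let $\mathbf U=\bigoplus_{j=0}^n\mathbf U^j$ be a graded $\mathbb Q_p$-space with an operator $N$ of degree $-1$. We make $U=\mathbf U\otimes K_0$ a $(\varphi,N)$-module by letting $\varphi$ act on $\mathbf U^j$ as $p^j$. Set $D=B\oplus U$.

Choose a grading of $B_K$ that splits its filtration $F_B$, and a graded $\mathbb Q_p$-form $\mathbf B$ of $B_K$; it need not be related to $\varphi$. Then $D_K=(\mathbf B\oplus\mathbf U)\otimes K$ is graded, and $\Sigma$ acts on its endomorphisms. Put $F^a_{\rm gr}=D_K^{\ge a}$.

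Let $\mathcal N$ be the group of $u\in GL(D_K)$ such that $u-1$ strictly lowers the degree. The map $u\mapsto uF_{\rm gr}$ identifies $\mathcal N$ with the open set of filtrations opposite to $D_K^{\le\cdot}$. If $uF_{\rm gr}$ and $F_{\rm gr}$ induce filtrations with the same weights on a graded subspace, then $u$ preserves this subspace. We write $u_B\in GL(B_K)$ for the diagonal block of $u$.

**2.2.** A *path* $w$ is a sequence $n\ge j_0>j_1>\dots>j_l\ge0$, $l\ge1$, each of whose $l$ steps is marked by an element of $\Sigma$ or by the symbol $N$. The mark $N$ is allowed only on steps of length one which are neither first nor last.

For $u\in\mathcal N$ let $\Phi_w(u)$ be the composition
$$\mathbf B^{j_0}_K\to\mathbf U^{j_1}_K\to\dots\to\mathbf U^{j_{l-1}}_K\to\mathbf B^{j_l}_K,\tag{2.2.1}$$
where each arrow is the corresponding block of $\sigma(u)$ or of $N$, according to its mark. The group $\Sigma$ acts on paths through their marks, and $\sigma\Phi_w(u)=\Phi_{\sigma w}(u)$. So $\Phi(u)=(\Phi_w(u))$ lies in the $\mathbb Q_p$-space
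$$\mathcal I:=\Big(\prod_w\operatorname{Hom}(\mathbf B^{j_0},\mathbf B^{j_l})\otimes K\Big)^\Sigma .$$
By Galois descent, $\mathcal I\otimes K$ is the whole product. *The space $\mathcal I$ is finite-dimensional and does not depend on $U$.* The one-step paths form a summand of $\mathcal I$, on which $\Phi(u)$ is just $u_B-1$.

**Proposition.** *Suppose that $(D,uF_{\rm gr})$ is admissible and that $\Phi_w(u)=0$ for all paths with more than one step. Then $(B,u_BF_B)$ is a subquotient of $(D,uF_{\rm gr})$ in the category of admissible modules.*

*Proof.* Consider the smallest graded subspace of $\mathbf U_K$ that contains the images of the blocks $\sigma(u):\mathbf B_K\to\mathbf U_K$, and is stable under $N$ and the blocks $\sigma(u):\mathbf U_K\to\mathbf U_K$, for all $\sigma$. It is $\Sigma$-stable, so it comes from a $(\varphi,N)$-submodule $U_1\subset U$. By assumption, the block $u:\mathbf U_K\to\mathbf B_K$ kills it.

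Therefore $u$ preserves $(U_1)_K$ and $(B\oplus U_1)_K$. So the induced filtrations on them have the same weights as $F_{\rm gr}$. The degree on $U$ equals the slope and $B$ is admissible, so $t_H=t_N$ on both submodules. Their quotient is $(B,u_BF_B)$. ∎

*Remark.* Let $U''\subset U'\subset U$ be submodules such that $u$ preserves $U''_K$ and $(B\oplus U')_K$. Then $\Phi(u)$ can be computed on the subquotient $B\oplus U'/U''$. In particular, if $U'=U''$ and $u_B=1$, then $\Phi(u)=0$.

## 3. The openness theorem.

**3.1.** Let $C$ be a smooth projective geometrically connected curve over $K$. Let $f:Y\to C$ be a morphism with $Y$ smooth projective of dimension $n\ge3$, and let a finite group $G$ act on $Y$ over $C$. Let $j:C^\circ\hookrightarrow C$ be a dense open subset over which $f$ is smooth, and $Y^\circ\subset f^{-1}(C^\circ)$ the complement of a $G$-stable relative normal crossings divisor.

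Fix an idempotent $e\in\mathbb Q_p[G]$. We assume that $eR^i(f|_{Y^\circ})_!\mathbb Q_p$ vanishes for $i\ne n-1$, and that for $i=n-1$ it is a local system $\mathbb L$ on $C^\circ$ which is pure of weight $n-1$. Set
$$B:=H^1(C_{\bar K},j_*\mathbb L).$$
This is the top weight quotient of $H^1_c(C^\circ_{\bar K},\mathbb L)$, i.e., the image of $eH^n_c(Y^\circ_{\bar K})$ in $H^n(Y_{\bar K})$.

So $\mathbb L$ and $B$ have de Rham realizations compatible with the period isomorphism. After a choice of an embedding $K\hookrightarrow\mathbb C$, they also have Hodge realizations with complex coefficients. The Hodge filtration on $B$ is computed by the filtered de Rham complex of $\mathbb L$, see [Z]. We use the same letters for all realizations.

Let ${\rm St}$ be the $(\varphi,N)$-module with basis $b_0,\dots,b_{n-1}$ such that $\varphi b_i=p^ib_i$, $Nb_i=b_{i-1}$. A point $c\in C^\circ(K)$ is a *Tate point* if $\mathbb L_c$ is semi-stable with $(\varphi,N)$-module ${\rm St}$ and weights $0,\dots,n-1$. By 1.2 (with $m=0$), this is an open condition. Consider the following conditions:

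(a) The Zariski closure of the geometric monodromy group of $\mathbb L$ contains $SL_n$.

(b) There is a Tate point.

(c) Over every finite extension of $K$ where $B$ is semi-stable, all morphisms of $(\varphi,N)$-modules $B\to{\rm St}$ and ${\rm St}(-1)\to B$ vanish.

Condition (c) would follow from the weight-monodromy conjecture. We check it directly in the cases needed.

**Theorem.** *Assume (a)–(c), and that $B$ is semi-stable. Let $W$ be a subquotient of $B$. Then every filtration on $W_K$ that is close enough to the given one is admissible, and the corresponding representation is geometric.*

We can enlarge $K$, so assume that $K/\mathbb Q_p$ is Galois. We can also assume that $W=B$. Indeed, write $W=B_2/B_1$. A filtration near the given one is its translate by an element of $GL(W_K)$ near 1. Lift this element to some $g\in GL(B_K)$ near 1 that preserves $B_1$ and $B_2$. Both submodules still satisfy $t_H=t_N$ for the filtration $gF_B$.

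**3.2.** *The family.* Choose distinct Tate points $c_1,\dots,c_m$ and a rational function $x$ which is étale at each of them. An effective divisor close to $2\sum c_i$ is given near $c_i$ by an equation $(x-t_i)^2=\epsilon_i$, and the $t_i,\epsilon_i$ are étale coordinates on $\operatorname{Sym}^{2m}C$. We also write $t_i$ for the corresponding point of $C$.

On an étale neighborhood $S$ of $2\sum c_i$, the line bundle of the divisor has a square root which extends the evident one over the locus $S_0$ where $\epsilon=0$. We get a family of double covers $C_s\to C$. For $s\in S_0$ the curve $C_s$ consists of two copies of $C$ glued at the points $t_i$.

The varieties $Y_s=Y\times_CC_s$ form a semi-stable family over $S$, smooth where all $\epsilon_i\ne0$. For such $s$, let $\rho_s$ be the quadratic character of $C_s/C$, and put
$$V_s:=H^1(C_{\bar K},j_*(\mathbb L\otimes\rho_s))\subset H^n(Y_{s\,\bar K},\mathbb Q_p).$$
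Write the de Rham realization in the form (1.2.1), on a small polydisc around $2\sum c_i$, with fiber $D_K$ and residues $N_i$. The Hodge filtration extends to the canonical extension ([Sc], [Ste]). So it is given by an analytic map $F(t,\epsilon)$ from the whole polydisc to the flag variety of $D_K$.

The limit over $S_0$ is described by the Picard–Lefschetz formula. One has $N_iN_j=0$ and $U_i^-:=\operatorname{Im}N_i\simeq\mathbb L_{t_i}$. Set
$$U^-:=\textstyle\bigoplus U_i^-,\qquad D^-:=\bigcap\operatorname{Ker}N_i,\qquad D^+:=D/U^-,\qquad U^+:=D/D^-.$$
Then $D^-=H^1(C,\{t_i\};j_*\mathbb L)$ and $D^+=H^1(C\smallsetminus\{t_i\},j_*\mathbb L)$. We have exact sequences
$$0\to U^-\to D^-\to B\to0,\qquad 0\to B\to D^+\to U^+\to0,\tag{3.2.1}$$
and $\sum N_i$ identifies $U^+$ with $U^-(-1)$. All these maps are strictly compatible with $F(t,0)$.

Similarly, on the locus where $\epsilon_j=0$ for all $j\ne i$, the Hodge filtration induces filtrations with constant weights on the numerator and the denominator of
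$$\bigcap_{j\neq i}\operatorname{Ker}N_j\Big/\sum_{j\ne i}\operatorname{Im}N_j.\tag{3.2.2}$$
This subquotient is the family attached to the single point $c_i$. It depends only on $(t_i,\epsilon_i)$.

**3.3.** Equip $D_K$ with the Frobenius structure from 1.2.

**Proposition.** *This structure comes from a $(\varphi,N_0)$-module $D$ over $K_0$, and $U_i^-\simeq{\rm St}$. There is a decomposition $D=B\oplus U$ with $U$ as in 2.1, $U\supset U^-$, and $D^-=B\oplus U^-$.*

*Proof.* (i) Let $Z\subset Y$ be the preimage of the complement of small open discs around the $c_i$, and $Z_i$ the preimage of a slightly larger closed disc around $c_i$. We view them as dagger varieties. Fix $t_i=c_i$. For small $\epsilon$, the variety $Y_s$ is covered by two copies of $Z$ and by double covers of the $Z_i$.

Restriction to the first copy of $Z$, and the Mayer–Vietoris boundary map at its intersection with the $i$-th piece, give morphisms of Frobenius structures
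$$H^n_{\rm dR}(Y_s)\to H^n_{\rm dR}(Z),\qquad H^{n-1}_{\rm dR}(Y_{c_i})\simeq H^{n-1}_{\rm dR}(Z_i)\to H^n_{\rm dR}(Y_s).$$
The covering makes sense for the whole family, $\epsilon=0$ included. So these maps are horizontal maps on the logarithmic de Rham cohomology. Thus they are constant in the trivialization (1.2.1), the first one kills the images of all $N_j$, and the second one lands in their kernels. Hence they are also morphisms for the structure of 1.2.

At $\epsilon=0$ they are the maps from the description of the limit. Namely, the second map identifies $\mathbb L_{c_i}$ with $U_i^-$. The first one, restricted to $D^-$, is the projection $D^-\to B$ followed by the injection $B\to H^n_{\rm dR}(Y\smallsetminus\bigcup Y_{c_i})\simeq H^n_{\rm dR}(Z)$.

So the graded pieces of $U^-\subset D^-\subset D$ are ${\rm St}^m$, $B$, ${\rm St}(-1)^m$ as Frobenius structures. Inertia acts through a finite quotient and is trivial on these pieces, so it acts trivially.

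(ii) For $(\varphi,N)$-modules $M_1,M_2$, put $M=M_1^\vee\otimes M_2$. The group $\operatorname{Ext}^1(M_1,M_2)$ is $H^1$ of the complex of finite-dimensional $\mathbb Q_p$-spaces $M\to M\oplus M\to M$ with differentials $(\varphi-1,N)$ and $(N,1-p\varphi)$. Its Euler characteristic is zero, its $H^0$ is $\operatorname{Hom}(M_1,M_2)$, and its $H^2$ is dual to $\operatorname{Hom}(M_2(-1),M_1)$. So (c) implies that both sequences (3.2.1) split. Lift $B$ to $D^-$, and let $U\subset D$ be the preimage of a lift of $U^+$ to $D^+$. Then $D=B\oplus U$.

The logarithm of the unipotent part of $\varphi_K$ on $U$ is a morphism $U^+\to U^-$. It vanishes, because ${\rm St}(-1)$ is generated by a vector of eigenvalue $q^n$, which does not occur in ${\rm St}$. So $\varphi_K$ is semisimple on $U$ with eigenvalues $q^j$, and we can take $\mathbf U^j=U^{\varphi=p^j}$. ∎

**3.4.** We now use the notation of §2. The operators $N_i$ kill $B$ and act on $\mathbf U$ with degree $-1$. By admissibility, the Hodge filtration of $\mathbb L_{c_i}$ is opposite to its slope filtration. So, after shrinking the polydisc, we can write $F(t,\epsilon)=u(t,\epsilon)F_{\rm gr}$ with an analytic map $u$ to $\mathcal N$. By 1.2,
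$$V_s\simeq\Big(D,\ \varphi,\ N_0+\textstyle\sum v(\epsilon_i)N_i,\ \exp\big(\sum\log(\epsilon_i)N_i\big)\,u(t,\epsilon)F_{\rm gr}\Big).\tag{3.4.1}$$

For $\ell\in K^m$ and $\nu\in\mathbb Q_p^m$, let $\Psi_t(\epsilon,\ell,\nu)\in\mathcal I$ be the value of $\Phi$ at $\exp(\sum\ell_iN_i)u(t,\epsilon)$, computed with $N=N_0+\sum\nu_iN_i$. It is $\mathbb Q_p$-analytic in $\epsilon$ and polynomial in $\ell,\nu$. The element $u(t,0)$ preserves $U^-$ and $D^-$, and induces the identity on $B$. So $\Psi_t(0,\ell,\nu)=0$ by Remark in 2.2.

Differentiate (2.2.1) in $\epsilon$ at $\epsilon=0$. In each term of the Leibniz formula, the arrows that precede the differentiated one land in $D^-$, and those that follow it factor through $D^+$. So *the derivative depends only on the operators induced by $u$ and $N$ on $D^\pm$, and on the map $D^-\to D^+$ induced by the derivative of $u$.* These data do not involve $\ell$ or $\nu$. Thus
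$$\Psi_t(\epsilon,\ell,\nu)=\textstyle\sum_iA_i\epsilon_i+O(\epsilon^2),\tag{3.4.2}$$
with $\mathbb Q_p$-linear maps $A_i:K\to\mathcal I$. By (3.2.2) and Remark in 2.2, $A_i=A_i(t_i)$ depends only on $t_i$, and it can be computed in the family attached to the single point $c_i$.

**Key lemma.** *As $t_i$ runs over any neighborhood of $c_i$ in $C(K)$, the images of the maps $A_i(t_i)$ span $\mathcal I$.*

It is proved in §5.

**3.5.** *Proof of the theorem in 3.1.* We can assume $\mathcal I\neq0$. Since $\mathcal I$ does not depend on $m$, we can take $m=2\dim\mathcal I$. By the key lemma, we can choose the $t_i$ one at a time so that the images of the first $m/2$ maps $A_i$ span $\mathcal I$, and so do those of the last $m/2$.

Then $A=\sum A_i:K^m\to\mathcal I$ is surjective, and no coordinate vanishes identically on its kernel. Pick $\epsilon^0\in\operatorname{Ker}A$ with all $\epsilon^0_i\ne0$. Pick also a linear section $\iota$ of $A$ and a lattice $\Lambda\subset\mathcal I$ such that $|(\iota z)_i|\le|p^2\epsilon^0_i|$ for all $z\in\Lambda$.

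For a large integer $k$ and $z\in\Lambda$, put $\epsilon=p^k(\epsilon^0+\iota z)$. Then $\log\epsilon$ is an analytic function of $z$ that does not depend on $k$. The valuations $v(\epsilon_i)=k+v(\epsilon_i^0)$ do not depend on $z$, and they stay in a bounded subset of $\mathbb Q_p$. So (3.4.2) gives
$$\Psi_t(\epsilon,\log\epsilon,v(\epsilon))=p^k\big(z+p^kR_k(z)\big),$$
where the maps $R_k$ are bounded and Lipschitz on $\Lambda$, uniformly in $k$. For large $k$, the contraction principle shows that $z\mapsto z+p^kR_k(z)$ maps $\Lambda$ onto $\Lambda$.

Thus every element of $p^k\Lambda$ is the value of $\Phi$ for one of the modules (3.4.1). Take an element whose components on paths with more than one step vanish, and whose one-step component is an arbitrary small $u_B-1$. By the proposition in 2.2, $(B,u_BF_B)$ is a subquotient of $V_s$. The filtrations $u_BF_B$ so obtained fill a neighborhood of $F_B$. ∎

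## 4. Hypergeometric local systems.

In this section we enlarge $K$ whenever it is convenient.

**4.1.** Let $\beta_1,\dots,\beta_n\in(0,1)$, $n\ge3$, be rational numbers whose least common denominator $M$ is prime to $p$. *We assume that the multiset $\beta\subset\mathbb Q/\mathbb Z$ is stable under multiplication by $p$, but not under multiplication by $-1$.*

Consider the $\mu_M^n$-covering of $(\mathbb G_m\smallsetminus\{1\})^n$ obtained by extracting $M$-th roots of the functions $1-x_j$. Map it to $\mathbb G_m$ by $x=\prod x_j$. Let $\psi$ be the character by which $\mu_M^n$ acts on $\prod(1-x_j)^{-\beta_j}$.

Let $d$ be the order of $p$ modulo $M$. A permutation of the coordinates of order $d$ sends $\psi$ to $\psi^p$; let $G=\mu_M^n\rtimes\mathbb Z/d$. The representation of $G$ induced from $\psi$ is absolutely irreducible. It is realized over $\mathbb Q_p$ on the field $\mathbb Q_p(\mu_M)$, where $\mathbb Z/d$ acts as the Galois group. Let $e\in\mathbb Q_p[G]$ be a corresponding primitive idempotent. After extension of scalars, the image of $e$ in any representation is isomorphic to the $\psi$-eigenspace.

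The next facts are standard (see [Ka] 5.3.1, 8.4.2, and [BH]). The sheaves $eR^ix_!\mathbb Q_p$ vanish for $i\ne n-1$. For $i=n-1$ one gets the restriction to $\mathbb G_m$ of $j_*\mathbb L$, where $\mathbb L$ is a geometrically absolutely irreducible local system of rank $n$ on $\mathbb P^1\smallsetminus\{0,1,\infty\}$, pure of weight $n-1$. Its local monodromy is regular unipotent at $0$ and a pseudo-reflection at $1$. Its exponents at $\infty$ are the $\beta_j$, up to a common sign.

By equivariant resolution of singularities, the pullback of $\mathbb L$ to any curve $C$ finite over $\mathbb P^1$ fits into the setting of 3.1.

For $a\in[0,1)$ with denominator prime to $p$, the Künneth formula gives, after extension of scalars,
$$H^1_c(\mathbb G_m,\,j_*\mathbb L\otimes x^a)=\bigotimes_jH^1_c\big(\mathbb G_m\smallsetminus\{1\},\,x^a(1-x)^{-\beta_j}\big).\tag{4.1.1}$$
Each factor is a line.

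- If $a=0$, the factor is the stalk at $0$, which is the trivial representation.
- If $a=\beta_j$, it has weight 0.
- Otherwise it is an eigenspace in $H^1$ of a Fermat curve of degree prime to $p$. It is spanned by $x^a(1-x)^{-\beta_j}dx/x$, and it has type $(1,0)$ exactly when $a<\beta_j$.

So $B_a:=H^1(\mathbb P^1,j_*(\mathbb L\otimes x^a))$ vanishes if $a=0$ or $a\in\beta$. Otherwise $B_a$ is a crystalline line whose Frobenius eigenvalue is a Weil number of absolute value $q^{n/2}$, and its Hodge filtration jumps at
$$\#\{j:\beta_j>a\}.\tag{4.1.2}$$

**4.2. Lemma.** *The pullback of $\mathbb L$ to any $C$ as above satisfies (a) and (b).*

*Proof.* It suffices to treat $C=\mathbb P^1$.

(a) The identity component of the monodromy group is reductive and contains a regular unipotent element, so it acts irreducibly. It is normalized by a pseudo-reflection, so its derived group is $SL_n$, $Sp_n$, or $SO_n$ (see [BH] §6). In the last two cases $\mathbb L^\vee$ is a twist of $\mathbb L$ by a character. This character is trivial at $0$ and, since $n\ge3$, at $1$. So it is trivial, and $\beta=-\beta$, contrary to our assumption.

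(b) The line of inertia invariants at $0$ embeds into $H^1_c(\mathbb G_m,j_*\mathbb L)$, so it is the trivial representation by (4.1.1). The graded pieces of the monodromy filtration at $0$ are therefore $\mathbb Q_p(-i)$, $0\le i<n$. The geometric monodromy of $\det\mathbb L$ is finite, so $\det\mathbb L$ differs from $\mathbb Q_p(-n(n-1)/2)$ by a character of finite order.

Apply 1.2 to a ramified cover of a small disc around $0$. The residue $N_1$ is regular nilpotent on $\mathbb L$. It has type $(-1,-1)$ on the limit Hodge structure, so the weights of $\mathbb L$ are $0,\dots,n-1$. It is also a morphism of Frobenius structures $\mathbb L\to\mathbb L(-1)$, so the eigenvalues of $\varphi_K$ are $\alpha,\alpha q,\dots,\alpha q^{n-1}$. The determinant shows that $\alpha$ is a root of unity. Finally, $N_0+vN_1$ is regular nilpotent for all but finitely many $v$. So, over a finite extension of $K$, there are Tate points near $0$. ∎

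**4.3.** Let $R$ be prime to $p$, and let $C_0\to\mathbb P^1$ be the cover obtained by extracting the $R$-th root of $x$. Put $B(C_0)=H^1(C_{0\,\bar K},j_*\mathbb L)$. After extension of scalars, it is the sum of the $B_a$ with $Ra\in\mathbb Z$.

**Proposition.** *For every $g\ge0$ there is a curve $C$ finite over $C_0$ which satisfies (a)–(c), and such that $B$ has a direct summand $B(C_0)\oplus T_1\oplus\dots\oplus T_g$. Each $T_i$ has all $\mathbb Q_p(-j)$, $0\le j\le n$, as subquotients.*

*Proof.* A nonzero morphism to ${\rm St}$ has $b_0$ in its image. A nonzero morphism from ${\rm St}(-1)$ is nonzero on its generator, whose eigenvalue is $q^n$. Moreover $N^n=0$ on ${\rm St}$. So (c) holds for any module on which $N^n$ maps the generalized $q^n$-eigenspace of $\varphi_K$ isomorphically onto the generalized $1$-eigenspace, and keeps doing so when $K$ is enlarged. For $B(C_0)$ both spaces vanish, so $C_0$ satisfies (a)–(c).

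Choose distinct Tate points $t_1,\dots,t_g\in\mathbb P^1$. Let $C$ be the compositum of $C_0$ and the double covers $y_i^2=(x-t_i)^2-p^k$, where $k$ is large. Then $B$ is the sum of $B(C_0)$ and of its twists $V_I$ by the products of the corresponding quadratic characters over nonempty subsets $I\subset\{1,\dots,g\}$.

Each $V_I$ is a member of the family of 3.2 for the curve $C_0$ and the preimages of the $t_i$, $i\in I$. By 3.3 and (3.4.1), it equals $B(C_0)\oplus U$ with $N=N_0+kN'$, where $N'$ is the sum of the residues. We have
$$N^n=N_0^n+nk\,N_0^{n-1}N',$$
and $N_0^{n-1}N':\mathbf U^n\to\mathbf U^0$ is bijective. So $N^n:\mathbf U^n\to\mathbf U^0$ is bijective for all but finitely many $k$. This proves (c).

Let $T_i$ be the $\mu_R$-invariant part of $V_{\{i\}}$. It is a member of the family of 3.2 for the curve $\mathbb P^1$, where $B_0=0$. So its module is of the form $(U,uF_{\rm gr})$. Every graded subspace between $\mathbf U^{<j}$ and $\mathbf U^{\le j}$ is stable under $N$ and $u$, so it defines a subrepresentation. This yields the subquotients $\mathbb Q_p(-j)$. ∎

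**4.4.** *Proof of the theorem from the introduction.* We can shift the weights by a Tate twist. Let us find a crystalline subquotient $W$ of some $B$ from 4.3 with the given weights, whose Newton polygon lies strictly above its Hodge polygon except at the ends.

Notice that for an orbit $\{a_1,\dots,a_s\}$ of multiplication by $p$ that avoids $0$ and $\beta$, the sum $\bigoplus B_{a_i}$ descends to an $s$-dimensional $\mathbb Q_p$-summand of $B(C_0)$. A field of degree $s$ acts on this summand, so it is isoclinic.

(i) *The case $p>r+1$.* Let $a_1<\dots<a_r$ be the numbers whose expansions in base $p$ are periodic, with periods the cyclic shifts of $(0,1,\dots,r-2,r)$. They form one orbit. Put $\gamma_i=i/(p-1)$; all its digits equal $i$. Then
$$a_1<\gamma_1<a_2<\dots<\gamma_{r-1}<a_r<\gamma_r<1.$$
Let $\beta$ consist of the $\gamma_i$, $i<r$, with multiplicities $h_{r+1-i}-h_{r-i}$, and of $\gamma_r$ with a multiplicity larger than 2 and than all the others. It is stable under multiplication by $p$. It is not stable under negation: this is clear if $\gamma_r\ne1/2$, and otherwise all its other elements lie below $1/2$. By (4.1.2), $W=\bigoplus B_{a_i}$ has the required weights up to a shift. It is isoclinic and its weights are not all equal, so the condition on the polygons holds.

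(ii) *The case where $h_1$ and $h_r$ occur once.* Assume $h_1=0$, $h_r=k$. Let $\beta$ consist of $k$ copies of each of $1/(p^3-1)$, $p/(p^3-1)$, $p^2/(p^3-1)$. It satisfies the assumptions of 4.1. Put $a=1/(p^2-1)$. Since
$$\frac p{p^3-1}<a<\frac{p^2}{p^3-1}<pa,$$
the summand $B_a\oplus B_{pa}$ has weights $0,k$. Take
$$W=(B_a\oplus B_{pa})\oplus\bigoplus_{1<i<r}\mathbb Q_p(-h_i),$$
which is a subquotient of $B$ for $g=r-2$. Its slopes are $k/2,k/2,h_2,\dots,h_{r-1}$. For $0<s<r$, the sum of any $s$ of them exceeds $h_1+\dots+h_s$, as required.

In either case, choose $K_1$ over which all the data are defined and $B$ is semi-stable, and whose ramification index is at least $2^r$. Let $D$ be the isocrystal of $W$. By the theorem in 3.1, for every finite $K/K_1$ a neighborhood of the filtration of $W$ consists of geometric filtrations.

It remains to ensure irreducibility. Consider the filtrations each of whose steps has Plücker coordinates linearly independent over $K_0$. A Grassmannian spans its Plücker space and $[K:K_0]\ge2^r$. So this is a nonempty Zariski open condition on the restriction of scalars of the flag variety from $K$ to $K_0$, and it defines a dense open set of $K$-points.

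Such a filtration is in general position with respect to every $K_0$-subspace $D'\subset D$. If $D'$ is a subisocrystal of rank $s$, $0<s<r$, then $t_H(D')=h_1+\dots+h_s<t_N(D')$. So the representation is irreducible. ∎

## 5. Proof of the key lemma.

We pass to the subquotient (3.2.2), so $m=1$, and write $t,\epsilon$ for $t_1,\epsilon_1$. All spaces are taken over $K$. We have $D^-=B\oplus U^-$ and $D^+=B\oplus U^+$. The graded components $U^-_a$, $0\le a\le n-1$, and $U^+_a$, $1\le a\le n$, are lines, and $N_1$ identifies $U^+_a$ with $U^-_{a-1}$. The operator $N_0$ is regular nilpotent on $U^-$ and on $U^+$.

**5.1.** *The derivative in $\epsilon$.* Fix $t$. Let $\xi$ be a local section of $F^a$ whose value at $\epsilon=0$ lies in $D^-$. Then $\nabla_{\partial/\partial\epsilon}\,\xi$ has no pole, and it lies in $F^{a-1}$. Its value at $\epsilon=0$, taken modulo $U^-+F^a$, depends only on $\xi(0)$. We get maps
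$$\theta(t):\operatorname{gr}_F^aD^-\to\operatorname{gr}_F^{a-1}D^+,$$
which are algebraic in $t$.

In the trivialization (1.2.1) one has $\nabla_{\partial/\partial\epsilon}\,\xi\equiv\partial_\epsilon\xi$ modulo $U^-$. So the map $\theta_t:D^-\to D^+$ induced by $u^{-1}\partial_\epsilon u$ at $(t,0)$ is homogeneous of degree $-1$. It is the transport of $\theta(t)$ by $u(t,0)^{-1}$.

**Lemma.** *(i) For all but finitely many $t$, the blocks $U^-_a\to U^+_{a-1}$, $2\le a\le n-1$, of $\theta_t$ are nonzero.*

*(ii) As $t$ varies, the blocks $B^n\to U^+_{n-1}$ of $\theta_t$ span $\operatorname{Hom}(B^n,U^+_{n-1})$, and the blocks $U_1^-\to B^0$ span $\operatorname{Hom}(U_1^-,B^0)$.*

*Proof.* The assertions concern the algebraic maps $\theta(t)$, so we can compute over $\mathbb C$. Let $\kappa:\operatorname{gr}^a\mathbb L\to\operatorname{gr}^{a-1}\mathbb L$ be induced by $\nabla_{\partial/\partial x}$. Since $\mathbb L$ is irreducible, no proper nonzero step of its Hodge filtration is horizontal. So these maps of lines, $1\le a\le n-1$, are nonzero for almost all $t$.

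Center the coordinate $x$ at $t$. Near $t$, a section $\xi$ of $F^a$ is represented in the filtered de Rham complex by a form $s(x,\epsilon)\,dx/\sqrt{x^2-\epsilon}$, where $s$ is a section of $F^{a-1}\mathbb L$. The image of $\xi$ in $U^+$ is its period over the vanishing cycle. In a flat frame of $\mathbb L$, this period is
$$\frac1{2\pi i}\oint\frac{s\,dx}{\sqrt{x^2-\epsilon}}=s(0,\epsilon)+\frac\epsilon4\,\partial_x^2s(0,\epsilon)+O(\epsilon^2).$$
If $\xi(0)\in D^-$, then $s(x,0)=x\,s_1(x)$, and $\xi(0)$ is represented near $t$ by $s_1dx$. Differentiating the period, we see that the $U^+$-component of $\theta(t)\xi(0)$ is $\frac12\kappa(s_1(0))$.

The image in $D^-$ of a vector $y\in F^a\mathbb L_t$ is represented near $t$ by $\pm\nabla\tilde y$, where $\tilde y$ is a section of $F^a\mathbb L$ through $y$. So the block $U^-_a\to U^+_{a-1}$ is $\pm\frac12\kappa^2$. This proves (i).

Since $F^n\mathbb L=0$, a nonzero element of $F^nB=F^nD^-$ is a nonzero form $s_1dx$ with values in $F^{n-1}\mathbb L$. It is nonzero at almost all $t$, which gives the first assertion of (ii). Poincaré duality exchanges $D^+$ for $\mathbb L$ with $D^-$ for $\mathbb L^\vee$, and $\theta(t)$ with minus its transpose. So the second assertion is the first one for $\mathbb L^\vee$. ∎

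**5.2.** *The monodromy in $t$.* Let $\mathcal P\subset GL(D^-)\times GL(D^+)$ be the group of pairs which preserve the sequences (3.2.1), act trivially on $B$, and act on $U^-$ and on $U^+\simeq U^-$ by the same element of $SL_n$. It is an extension of $SL_n$ by $\operatorname{Hom}(B,U^-)\times\operatorname{Hom}(U^+,B)$.

Let $\mathcal P_-\subset\mathcal P$ be the subgroup of elements $u$ such that $u-1$ strictly lowers the degree. It contains the pairs induced by $u(t,0)$.

Let $\mathcal Z$ be the Zariski closure of the set of pairs $(F(t,0),\theta(t))$, where $t$ runs over our neighborhood. Here $F(t,0)$ is viewed as a pair of filtrations on the fixed spaces $D^-$ and $D^+$.

**Lemma.** *$\mathcal Z$ is stable under $\mathcal P$.*

*Proof.* The pairs in question are the parallel transports of algebraic data on the $t$-curve. The Zariski closure of the graph of a fundamental solution of a connection is stable under the identity component of its differential Galois group. Our connection on $D^-\oplus D^+$ has regular singularities, so this group is the Zariski closure $\mathcal G$ of the monodromy group. Since $\mathcal P$ is connected, it suffices to show that $\mathcal G\supset\mathcal P$.

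The group $\mathcal G$ maps onto the monodromy group of $\mathbb L$, which is reductive and contains $SL_n$ by (a). The kernel is an $SL_n$-submodule of $\operatorname{Hom}(B,U^-)\times\operatorname{Hom}(U^+,B)$. As $n\ge3$, the standard representation is not self-dual. So the kernel is a product of submodules of the two factors, and the first of them equals $\operatorname{Hom}(B/B',U^-)$ for a subspace $B'\subset B$.

The class of the extension of local systems $0\to\mathbb L_t\to H^1(C,\{t\};j_*\mathbb L)\to B\to0$ is, up to sign, the inclusion $B\hookrightarrow H^1(C^\circ,\mathbb L)$. The monodromy of its restriction to $B'$ factors through a reductive group, so this restriction splits. Hence $B'=0$. The second factor is treated by duality. ∎

**5.3.** Let $\Theta$ be the set of maps $\theta:D^-\to D^+$ of degree $-1$ such that $(F_{\rm gr},\theta)\in\mathcal Z$.

**Lemma.** *$\Theta$ spans the space of all maps $D^-\to D^+$ of degree $-1$.*

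*Proof.* By 5.2, $\Theta$ contains all $\theta_t$ and is stable under the degree-preserving elements of $\mathcal P$. These include the diagonal torus of $SL_n$; let $\chi_a$ be its character on $U^-_a$. The four kinds of blocks have the following characters:
$$U^-_a\to U^+_{a-1}:\ \chi_{a-2}-\chi_a,\qquad B^a\to U^+_{a-1}:\ \chi_{a-2},\qquad U^-_a\to B^{a-1}:\ -\chi_a,\qquad B^a\to B^{a-1}:\ 0.$$
For $n\ge3$, the characters of the first three kinds are nonzero and pairwise distinct. So the span of $\Theta$ contains each block of these kinds of every $\theta_t$. By the lemma in 5.1, it contains all maps of the first kind, all maps of the second kind with $a=n$, and all maps of the third kind with $a=1$.

The span is also stable under the Lie algebra of the degree-preserving part of $\mathcal P$. Hence it is stable under precomposition with maps $B^a\to U^-_a$, and under postcomposition with maps $U^+_a\to B^a$. From the maps of the first kind we thus get those of the second and third kinds for $2\le a\le n-1$. From the latter two kinds we get all maps $B^a\to B^{a-1}$. ∎

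**5.4.** *End of the proof.* Let $\lambda$ be a linear functional on $\mathcal I$ that kills the images of all $A(t)$. Extend it to $\mathcal I\otimes K$, and write it as a family of functionals $\lambda_w$ on the spaces $\operatorname{Hom}(B^{j_0},B^{j_l})$. We must show that all $\lambda_w$ vanish.

View $\Phi_w$ as a polynomial in independent variables $u_\tau$, $\tau\in\Sigma$, which stand for the $\tau(u)$. Let $\delta_{\sigma,\theta}\Phi$ be its derivative when $u_\sigma$ moves in the direction $u_\sigma\theta$. By 3.4, it is a function of $(u_\tau)\in\mathcal P_-^\Sigma$ and of the map $\theta:D^-\to D^+$, and
$$A(t)\epsilon=\sum_\sigma\sigma(\epsilon)\ \delta_{\sigma,\sigma(\theta_t)}\Phi\,\big((\tau u(t,0))_\tau\big).$$

The $\sigma$ are linearly independent, so $\lambda$ kills each summand. The resulting identity is an identity of power series in the variables $\tau(t)$. These form a coordinate system on the restriction of scalars of the $t$-line, so the identity holds when they vary independently. Pass to the Zariski closure in one variable at a time, and apply 5.2 and 5.3. We get
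$$\lambda\big(\delta_{\sigma,\theta}\Phi((u_\tau))\big)=0\tag{5.4.1}$$
for all $\sigma$, all $(u_\tau)\in\mathcal P_-^\Sigma$, and all $\theta$ of degree $-1$.

Let us expand (5.4.1). A *head* is an initial part of a path, from $B$ to degree $i$, whose later vertices are taken in $U^-$. A *tail* is a final part of a path, from degree $i-1$ to $B$, whose earlier vertices are taken in $U^+$. Either of them may be empty; it is then the identity map of $B^i$, respectively $B^{i-1}$.

A differentiated $\sigma$-step that starts in degree $i$ is a block of $u_\sigma\theta$. If the step has length one, this is a block of $\theta$. If it is longer, this is a block of $\theta$ with values in $U^+_{i-1}$ followed by a block of $u_\sigma$, because $u_\sigma$ is the identity on $B\subset D^+$.

So (5.4.1) is a sum of terms indexed by a head $w'$ and a tail $w''$. Let $w$ be the path obtained by joining them by a $\sigma$-step of length one. The corresponding term is the value on $w''\theta w'$ of the functional

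- $\lambda_w+\lambda_{w^\flat}$, if $w''$ begins with a $\sigma$-step; here $w^\flat$ is obtained from $w$ by merging that step with the inserted one;
- $\lambda_w$, otherwise.

The following matrix entries are independent coordinates: those of $\theta$, and, for each $\tau$, those of the degree-lowering blocks $B\to U^-$, $U^+\to B$, and $U^-\to U^-$ of $u_\tau$. The blocks $U^+\to U^+$ coincide with the last ones through $N_1$. Every matrix entry of $w''\theta w'$ is a monomial in these coordinates. Its coefficient is nonzero, since $N_0$ is regular on $U^\pm$.

This monomial determines $w'$, $w''$, and the entry. Indeed, its factor from $\theta$ determines $i$ and tells whether $w'$ and $w''$ are empty. Its factors from $B\to U^-$ and $U^+\to B$ determine the first and the last step. Its factors from $U^-\to U^-$ involve degrees $\ge i$ if they come from the head, and degrees $\le i-2$ if they come from the tail. The steps not yet accounted for have length one and are marked by $N$.

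Therefore all the functionals listed above vanish. We need two instances of this.

Taking the empty tail, we get $\lambda_w=0$ for every path $w$ whose last step has length one.

Taking the tail that consists of a single $\sigma$-step, we get $\lambda_{w^\flat}=-\lambda_w$. Here $w^\flat$ is any path whose last step is marked by $\sigma$ and has length $l>1$, and $w$ is obtained from it by cutting this step into $\sigma$-steps of lengths $1$ and $l-1$.

Induction on the length of the last step now shows that all $\lambda_w$ vanish. ∎
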